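\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\st}[2]{\medskip\noindent{\bf #1:} {\em #2}\medskip}
\newcommand{\pf}{\noindent{\em Proof:} }

\begin{document}

\begin{center}
{\Large\bf Anyon correlation functions and the Schmid transition}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Schmid and Bulgadaev predicted that a quantum particle in a periodic potential with Ohmic friction is localised when the dimensionless friction exceeds one, however weak the potential, and moves as if there were no potential when the friction is less than one, however strong the potential. We prove both statements for the mean square displacement in imaginary time, uniformly in the temperature. The same proof shows that the discrete Gaussian chain with couplings $1/r^2$ roughens at inverse temperature exactly one. The main tool is the expansion of anyon correlation functions in eigenfunctions of the Calogero-Sutherland model.
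\end{abstract}

\section{Introduction}

A particle coupled to an Ohmic heat bath in the manner of Caldeira and Leggett \cite{CaLe} is the standard model of friction in quantum mechanics. With a cosine potential it describes a resistively shunted Josephson junction, and it is closely related to an impurity in a Luttinger liquid \cite{KF}. Schmid \cite{Sch} and Bulgadaev \cite{Bul} predicted a transition at zero temperature when the dimensionless friction $1/g$ equals one, independently of the mass and of the height of the potential; see also \cite{FZw}. Their argument uses perturbation theory at the two ends of the coupling range. It does not control the region in between, and both the existence and the shape of the transition line have been disputed \cite{Mur,Mas}.

The rigorous results known to us concern a lattice version, the discrete Gaussian chain with couplings of order $1/r^2$. Kjaer and Hilhorst \cite{KH} found a self-dual choice of couplings and computed the logarithmic fluctuations at the self-dual point. Fr\"ohlich and Zegarlinski \cite{FZ} proved localisation at sufficiently low temperature. Garban \cite{Gar} proved, for a particular family of couplings and at sufficiently high temperature, that the chain has the same scaling limit as the Gaussian one. These results do not locate the transition. In this paper we locate it, for the chain and for the particle, at every strength of the potential.

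Our starting point is the work of Carey and Langmann \cite{CL}. They showed that a product of anyon fields intertwines the Calogero-Sutherland (CS) Hamiltonian with its second quantisation, so that anyon correlation functions are diagonalised by Jack polynomials. The Boltzmann weight of the Coulomb gas attached to our models is the squared modulus of such a correlation function. We use this to express the variance of one Fourier mode of the field, in the scaling limit, as an average over a Markov chain. The formula holds from weak to strong coupling and shows that the mode is screened for every $g<1$. Correlation inequalities and M\"obius invariance transfer this to all long wavelength modes of the original models. A duality then gives the case $g>1$.

Several ingredients are not new. Fendley, Lesage and Saleur \cite{FLS} computed the partition function of the Coulomb gas with Jack polynomials. The differential equation in Section 4.2 is the one attached to this partition function in \cite{DT,BLZ1}. The quantity in Proposition 1 corresponds to the first excited eigenvalue of the $Q$-operator, for which a differential equation was proposed in \cite{BLZ2}. We use none of the conjectures in these papers. The scaling limit in finite volume was constructed for all $g<1$ by Lacoin, Rhodes and Vargas \cite{LRV}. We need estimates which are analytic in $g$ and quantitative, and we prove them by the method of Brydges and Kennedy \cite{BK}. The duality is that of \cite{KH}.

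\section{Summary}

Let $N\geq2$ be an integer, the inverse temperature. The free field is $\phi=\theta+\phi^0$, where $\theta$ is uniform on $[0,2\pi)$ and $\phi^0$ is an independent centred Gaussian field with covariance
$$
E\,\phi^0(t)\phi^0(t')=\frac1N\sum_{\omega\neq0}\frac{e^{i\omega(t-t')}}{A(\omega)},\qquad \omega\in\frac{2\pi}N\Z .
$$
We study two models, both depending on a parameter $g>0$.

\medskip\noindent
{\em The particle.} Here $t\in\R/N\Z$ and $A(\omega)=(|\omega|+m\omega^2)/2\pi g$ with $m>0$. The free measure is reweighted by $\exp(\kappa\int_0^N\cos\phi(t)\,dt)$, where $0<\kappa<\infty$. This is the Caldeira-Leggett path integral.

\medskip\noindent
{\em The chain.} Here $t\in\Z/N\Z$ and $\omega\in(-\pi,\pi]$. The function $A$ is even, continuous, independent of $N$, positive for $\omega\ne0$, and
\begin{equation}\label{A}
A(\omega)=\frac{|\omega|}{2\pi g}+O(\omega^2).
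\end{equation}
The weight is $\exp(\kappa\sum_t\cos\phi(t))$, where $0<\kappa\leq\infty$. The limit $\kappa=\infty$ is the discrete Gaussian chain, with $\phi(t)\in2\pi\Z$.

\medskip
Write $\av{\cdot}$ for the normalised expectation, and let
$$
D_N(t)=\av{(\phi(t)-\phi(0))^2},\qquad t\in\Z,\quad 1\leq t\leq N/2 .
$$
Without the potential, $D_N(t)=4g\log t+O(1)$. We will prove that in both models, for all allowed $m$, $A$ and $\kappa$, and uniformly in $N$ and $t$,
\begin{equation}\label{main}
D_N(t)=\begin{cases}O(1)&\text{if } g<1\quad\text{(Theorem 2)},\\[2pt]
4g\log t+O(1)&\text{if } g>1\quad\text{(Theorem 3)}.\end{cases}
\end{equation}
Thus the mobility, defined as the limit of $D_N(t)/(4g\log t)$, jumps from $0$ to $1$ at $g=1$.

As an example, take integer heights $n_i$ with weight $\exp(-\beta\sum_{i<j}(n_i-n_j)^2/|i-j|^2)$, the couplings being periodised. For $\phi=2\pi n$ one finds $A(\omega)=\beta(\pi|\omega|-\omega^2/2)/2\pi^2$, so $g=1/\beta$. The variance of $n_t-n_0$ is therefore bounded for $\beta>1$ and equals $(\pi^2\beta)^{-1}\log t+O(1)$ for $\beta<1$.

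We make no claim about $g=1$, or about transport in real time.

\section{Preliminaries}

\subsection{Notation}
Let $\T=\R/2\pi\Z$ and $h=1-g$. Constants $C,c>0$ may depend on the parameters of the model, but never on $N$ or on a cutoff. We write $E$ for free expectations. For a configuration $X$ of charges $\sigma_j=\pm1$ at points $u_j$, put
$$
\rho_X(F)=\sum_j\sigma_jF(u_j),\qquad \rho_X(I)=\rho_X(1_I),\qquad \rho_1=\sum_j\sigma_je^{iu_j}.
$$

\subsection{Correlation inequalities}
Consider a field $\theta+\phi^0$ as above, with any continuous Gaussian $\phi^0$, reweighted by $\exp\int\cos\phi\,d\nu$, where $\nu$ is a finite positive measure. Let $\Lambda$ be a centred variable which is jointly Gaussian with $\phi^0$. The following inequalities are of Ginibre type \cite{Gin,FP}.

\st{Lemma 1}{The quantity $\av{|\Lambda|^2}$ decreases when $\nu$ increases. It increases when the covariance of $(\phi^0,\Lambda)$ increases as a quadratic form. In particular $\av{|\Lambda|^2}\leq E|\Lambda|^2$.}

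\pf We may take $\Lambda$ real. By approximation, we may assume that there are finitely many Gaussian variables with invertible covariance, $\theta$ being replaced by a Gaussian of large variance. Take two independent copies and put $\phi_\pm=(\phi\pm\phi')/2$. These are independent and identically distributed under the free measure. The product of the two weights is $\exp(2\int\cos\phi_+\cos\phi_-\,d\nu)$, which is a positive definite kernel in $(\phi_+,\phi_-)$. Also
$$
\Lambda^2-\Lambda'^2=4\Lambda_+\Lambda_-,\qquad \cos\phi-\cos\phi'=-2\sin\phi_+\sin\phi_- .
$$
Hence $\Lambda^2$ has non-positive covariance with $\cos\phi(u)$, and non-negative covariance with the square of any linear functional. Differentiating in $\nu$ and in the inverse covariance gives the result.\QED

Expanding the exponential turns the partition function into that of a neutral Coulomb gas. Gaussian integration by parts gives
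\begin{equation}\label{ibp}
\av{|\Lambda|^2}=E|\Lambda|^2-\av{|\rho_X(F)|^2},\qquad F(u)=E\,\phi^0(u)\Lambda ,
\end{equation}
where the last average is taken in this gas.

\subsection{Jack polynomials}
Let $0<g<1$, $z_j=e^{iu_j}$ and $\Delta(z)=\prod_{i<j}(z_i-z_j)$. Give $\T^n$ the measure $\frac1{n!}|\Delta|^{2g}\prod_j du_j/2\pi$. The normalised Jack Laurent polynomials $J_\lambda$ with parameter $1/g$, where $\lambda_1\geq\dots\geq\lambda_n$ are integers, form an orthonormal basis of the symmetric functions. Multiplied by $|\Delta|^g$, they are the CS eigenfunctions. Put
$$
s_i=\lambda_i+g(n-i),\qquad S(t)=\frac{t^2-(g-\frac12)^2}{t^2-\frac14}.
$$
We need two facts from \cite[Ch.~VI, \S\S 6 and 10]{Mac}. The Cauchy identity and the norm formula give, for $|z_i|<1=|w_j|$,
\begin{equation}\label{cauchy}
\prod_{i,j}(1-z_i\bar w_j)^{-g}=\sum_\lambda k_\lambda J_\lambda(z)\overline{J_\lambda(w)},\qquad
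k_\lambda=\prod_{i}\frac{\Gamma(s_i+g)}{\Gamma(g)\Gamma(s_i+1)}\quad(\lambda_n\geq0),
\end{equation}
with $k_\lambda=0$ if $\lambda_n<0$. The Pieri rules say that multiplication by $p_1=\sum_j z_j$ maps $J_\lambda$ into the span of the $J_{\lambda+e_i}$, and that the squared moduli of its matrix elements are
\begin{equation}\label{pieri}
\Pi_i(\lambda)=\prod_{j\neq i}S(s_i-s_j+\tfrac12).
\end{equation}

\section{Anyon correlation functions}

\subsection{The Coulomb gas}
Take the anyon fields of \cite{CL} with statistics parameter $\sqrt g$. The correlation function of $n$ such fields and $n$ adjoints has modulus
$$
|\Delta(z)\Delta(w)|^g\prod_{i,j}|z_i-w_j|^{-g}.
$$
Its square is the Boltzmann weight of $n$ positive and $n$ negative charges, for the field with covariance $\sum_{k\neq0}g|k|^{-1}e^{ik(u-u')}$ on $\T$. Apart from the Vandermonde factors, the correlation function is the kernel (\ref{cauchy}). Let $\cK_n$ be the operator with this kernel, which is diagonal in the CS eigenbasis. For $g<\frac12$ it is Hilbert-Schmidt. Writing the squared fugacity as $\mu\Gamma(g)^2$, we have
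\begin{equation}\label{Z}
Z=\sum_{n\ge0}(\mu\Gamma(g)^2)^n\|\cK_n\|_{\rm HS}^2,\qquad
Z\av{|\rho_1|^2}=\sum_{n\ge1}(\mu\Gamma(g)^2)^n\|[p_1,\cK_n]\|_{\rm HS}^2 .
\end{equation}
By (\ref{ibp}), the variance of the first Fourier mode is $g-g^2\av{|\rho_1|^2}$.

To evaluate it, put
$$
f(s)=\frac{\Gamma(s+g)^2}{\Gamma(s+1)^2},\qquad \eta(s)=\frac{h}{(s+\frac h2)(s+1-\frac h2)} .
$$
Consider infinite paths starting at $s\geq0$, with steps of length $1$ or $g$, and with finitely many steps of length $g$. For $j=0,1$, give a step $s'\to s'+g$ the weight $\mu f(s')$ and a step $s'\to s'+1$ the weight $1-j\eta(s')$. Let $F_j(s)$ be the sum over all paths of the product of the weights.

Unit steps start at least one unit apart, so the products of the factors $1-\eta$ are uniformly bounded. The function $f$ is decreasing and of order $(1+s)^{2g-2}$. For $g<\frac12$ the coefficient of $\mu^n$ in $F_j(s)$ is therefore at most $C^{n+1}n!^{2g-1}$. So $F_j$ is entire in $\mu$, and $F_j(s)\to1$ as $s\to\infty$.

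\st{Proposition 1}{For $g<\frac12$ we have $Z=F_0(0)$ and
$$g-g^2\av{|\rho_1|^2}=\frac g2\Big(1-\frac{F_1(0)}{F_0(0)}\Big).$$}

\pf A partition $\lambda$ with at most $n$ parts corresponds to the path from $0$ whose steps of length $g$ start at $s_n<\dots<s_1$. So (\ref{cauchy}) gives $Z=F_0(0)$.

For the second formula we may assume, by continuity, that $g$ is irrational. Put $y_i=s_i+g/2$. From $k_{\lambda+e_i}(s_i+1)=k_\lambda(s_i+g)$ we get
$$
(k_{\lambda+e_i}-k_\lambda)^2=\frac{h}{2y_i+1}\,(k_\lambda^2-k_{\lambda+e_i}^2).
$$
This includes the case $i=n$, $\lambda_n=-1$. Multiply by $\Pi_i(\lambda)$, sum, and shift $\lambda$ in the second term:
$$
2g\,\|[p_1,\cK_n]\|_{\rm HS}^2=gh\sum_\lambda k_\lambda^2\sum_i\Big(\frac{\Pi_i(\lambda)}{y_i+\frac12}-\frac{\Pi_i(\lambda-e_i)}{y_i-\frac12}\Big).
$$
Here (\ref{pieri}) vanishes whenever a shifted sequence fails to be decreasing. Now evaluate the partial fraction expansion
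$$
\prod_iS(\xi-y_i)=1+gh\sum_i\Big(\frac{\Pi_i(\lambda)}{\xi-y_i-\frac12}-\frac{\Pi_i(\lambda-e_i)}{\xi-y_i+\frac12}\Big)
$$
at $\xi=0$. This gives
$$
\|\cK_n\|_{\rm HS}^2-2g\,\|[p_1,\cK_n]\|_{\rm HS}^2=\sum_\lambda k_\lambda^2\prod_iS(y_i).
$$
With $\chi(s)=(s-\frac h2)/(s+\frac h2)$ one has $S(y_i)=\chi(s_i+g)/\chi(s_i)$ and $1-\eta(s)=\chi(s)/\chi(s+1)$. Along a path these ratios telescope. Since $\chi(0)=-1$ and $\chi(\infty)=1$, the product $\prod_iS(y_i)$ equals minus the product of $1-\eta$ over the unit steps. Hence $Z(1-2g\av{|\rho_1|^2})=-F_1(0)$.\QED

\subsection{Continuation to $g<1$ and screening}
For $g\geq\frac12$ the sums $F_j$ diverge, but their ratio can be continued. Let $0<g<1$ and $\mu\geq0$. The equation
\begin{equation}\label{ode}
\psi''=(e^t+\mu e^{gt})\psi
\end{equation}
has a positive solution $\psi_0$ which decays as $t\to+\infty$. Put $\Phi_0(s)=\int_\R e^{st}\psi_0(t)\,dt$ for $s>0$. Then
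\begin{equation}\label{rec}
s^2\Phi_0(s)=\Phi_0(s+1)+\mu\Phi_0(s+g).
\end{equation}
Let $\Psi_0(s)$ denote the right hand side, which is defined for all $s\geq0$. Consider the Markov chain started at $0$ which moves from $s$ to $s+1$ with probability $P(s)=\Phi_0(s+1)/\Psi_0(s)$, and to $s+g$ otherwise. Define
\begin{equation}\label{v}
v(g,\mu)=\frac g2\;{\bf E}\Big[1-\prod_{\text{unit steps }s\to s+1}(1-\eta(s))\Big].
\end{equation}

\st{Proposition 2}{The function $v$ extends holomorphically to a neighbourhood of $(0,1)\times[0,\infty)$. For $g<\frac12$ it equals $\frac g2(1-F_1(0)/F_0(0))$. For every $g\in(0,1)$,
\begin{equation}\label{screen}
|v(g,\mu)|\leq C\mu^{-1/4}.
\end{equation}}

The estimate (\ref{screen}) has a simple meaning: at large fugacity the chain makes no unit step until it is far from the origin.

\subsection*{Appendix A. Proof of Proposition 2}

{\bf A.1 The estimate.} As the Laplace transform of a positive function, $\Phi_0$ is log-convex. Together with (\ref{rec}) this gives
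$$
\Big(\frac{\Phi_0(s+1)}{\Phi_0(s+g)}\Big)^{1/h}\leq\Big(\frac{\Phi_0(s+1+g)}{\Phi_0(s+1)}\Big)^{1/g}\leq\Big(\frac{(s+1)^2}{\mu}\Big)^{1/g}.
$$
So $P(s)\leq(s+1)^{2h/g}\mu^{-1/g}$. Since $P\leq1$, we obtain $P(s)\leq P(s)^{g/4}\leq(s+1)^{h/2}\mu^{-1/4}$. The bracket in (\ref{v}) is at most $C\sum\eta(s)$ in modulus, the sum being over the unit steps. After $k$ steps the chain lies in $[gk,k]$. Therefore
$$
|v|\leq C\mu^{-1/4}\sum_{k\geq0}(k+1)^{h/2-2}\le C\mu^{-1/4}.
$$

\noindent{\bf A.2 Analyticity.} Let $(g,\mu)$ range over a small complex neighbourhood of a point of $(0,1)\times[0,\infty)$. The Liouville-Green construction \cite[Ch.~6]{Olv} gives a decaying solution $\psi_0$ of (\ref{ode}) which is holomorphic in the parameters. For some $T$ it satisfies ${\rm Re}(-\psi_0'/\psi_0)\geq\frac12e^{t/2}$ on $[T,\infty)$. Define
$$
(\mathcal G\psi)(t)=\frac hg\int_0^\infty\big(e^{-h\tau/2}-e^{-(1-h/2)\tau}\big)\,e^{t+\tau}\psi(t+\tau)\,d\tau .
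$$
We solve $\psi_1''=(e^t+\mu e^{gt})\psi_1-\mathcal G\psi_1$ in the form $\psi_1=\psi_0w$ with $w(\infty)=1$. The equation becomes
$$
w'(t)=\psi_0(t)^{-2}\int_t^\infty\psi_0\,\mathcal G(\psi_0w)\,dt' .
$$
The difference of exponentials in $\mathcal G$ is $O(\tau)$. Hence $|\mathcal G(\psi_0w)|\leq C|\psi_0|\,\|w\|_\infty$ on $[T,\infty)$, and the right hand side above is at most $Ce^{-t/2}\|w\|_\infty$. For large $T$, iteration gives a solution which is holomorphic in the parameters.

Taking the two integrals in $\mathcal G$ as new unknowns turns the equation into a linear differential system of order four, so $\psi_1$ extends to $\R$. As $t\to-\infty$ the matrix of this system converges, and the limit has eigenvalues $0,0,h/2,1-h/2$. Thus $\psi_0$ and $\psi_1$ are $O(e^{\delta|t|})$ there for every $\delta>0$, locally uniformly in the parameters. So $\Phi_j(s)=\int e^{st}\psi_j\,dt$ is holomorphic in $(s,g,\mu)$ for ${\rm Re}\,s>0$ and $j=0,1$. Moreover
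$$
s^2\Phi_1(s)=(1-\eta(s))\Phi_1(s+1)+\mu\Phi_1(s+g)=:\Psi_1(s).
$$
For real parameters, $H=\Psi_1/\Psi_0$ satisfies
\begin{equation}\label{H}
H(s)=P(s)(1-\eta(s))H(s+1)+(1-P(s))H(s+g),\qquad s\geq0 .
\end{equation}
Also $H(s)\to1$ as $s\to\infty$, because $\psi_1/\psi_0\to1$. Iterating (\ref{H}) shows that $H(0)$ is the expectation of the product in (\ref{v}). Thus $v=\frac g2(1-\Psi_1(0)/\Psi_0(0))$, which is holomorphic since $\Psi_0(0)>0$ at real parameters.

\medskip\noindent{\bf A.3 The case $g<\frac12$.} Now $\psi_0(t)$ is asymptotic to a positive multiple of the Bessel function $K_0(2e^{t/2})$. So $\Gamma(s+1)^2/\Psi_0(s)$ has a positive limit $c_0$ as $s\to\infty$. Splitting off the first step of a path shows that $H_j(s)=\Gamma(s+1)^2F_j(s)/\Psi_0(s)$ satisfies (\ref{H}) with $\eta$ replaced by $j\eta$. Iteration gives $H_0(0)=c_0$ and $H_1(0)=c_0H(0)$. Hence $F_1(0)/F_0(0)=H(0)$.\QED

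\section{Regularised fields}

\subsection{Motivation and definitions}
We want to apply Proposition 2 to models with a short distance cutoff. A M\"obius transformation will make this cutoff depend on the position, so we allow for that from the start.

An {\em arc} is a set $I=[u,u+l)\subset\T$ with $0<l=|I|\leq\pi$. On arcs we use the measure
$$
dI=\frac{du\,dl}{4\sin^2(l/2)} .
$$
Regarded as a measure on unordered pairs of endpoints, it is M\"obius invariant. Fix a constant $K\geq1$. A {\em regularisation of accuracy $\eps$} consists of a measurable family $\cI$ of arcs and a measure $\nu$ of mass $2\pi$ on $\T$, with the following properties.
\begin{itemize}
\item[(R1)] The lengths of the arcs in $\cI$ are bounded away from zero. Every arc of length at least $\eps$ is in $\cI$. Every arc which contains a member of $\cI$ is in $\cI$.
\item[(R2)] $\nu(I)\leq K|I|$ for $I\in\cI$, and $|\nu(I)-|I||\leq K\eps$ for all arcs.
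\end{itemize}
Let $\xi$ be white noise with respect to $dI$, and put
$$
\phi(u)=\theta+\sqrt{2g}\,\xi(\{I\in\cI:u\in I\}),\qquad \varsigma(u)=\int_\cI1_I(u)\,dI .
$$
For a coupling $x\geq0$, reweight by
\begin{equation}\label{wt}
\exp\Big(2x\int e^{g\varsigma(u)}\cos\phi(u)\,d\nu(u)\Big).
\end{equation}
Let $\phi_1=\int\phi(u)e^{iu}du/2\pi$ and $v_{\cI,\nu}(x)=\av{|\phi_1|^2}$.

The {\em uniform} regularisation has $\nu=du$ and contains just the arcs of length at least $\eps$. We denote its $v_{\cI,\nu}$ by $v_\eps$. Its $k$-th Fourier mode has free variance
\begin{equation}\label{ck}
c_\eps(k)=\frac g{\pi k^2}\int_\eps^\pi\frac{\sin^2(kl/2)}{\sin^2(l/2)}\,dl\;\geq\;
\max\Big\{\frac g{|k|}\Big(1-\frac{\eps|k|}\pi\Big),\ \frac{g}{|k|(1+C\eps|k|)}\Big\}
\end{equation}
for small $\eps$. The first bound follows from Fej\'er's integral. For the second, when $\eps|k|\geq1$, integrate over $[\eps,10\eps]$ only. As $\eps\downarrow0$, $c_\eps(k)$ increases to $g/|k|$, and the covariance at distance $d$ increases to $-2g\log\sin(d/2)$.

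\subsection{The effective potential}
Write $\phi=\varphi+\zeta$, where $\zeta$ is the contribution of the arcs of length at most $\ell$. Averaging (\ref{wt}) over $\zeta$ gives $e^{V_\ell(\varphi)}$, with the Mayer series
$$
V_\ell=\sum_{n\geq1}x^nV_{\ell,n},\qquad V_{\ell,n}(\varphi)=\frac1{n!}\int U_n^\ell(X)\,e^{i\rho_X(\varphi)}\,dX .
$$
Here $dX$ means integration against $\nu^{\otimes n}$ and summation over the signs, and
\begin{equation}\label{U}
U_n^\ell(X)=\prod_je^{g\varsigma_\ell(u_j)}\sum_{\text{connected graphs}}\ \prod_{\text{edges }ij}\big(e^{-2g\sigma_i\sigma_j\gamma_\ell(u_i,u_j)}-1\big).
\end{equation}
In this formula $\gamma_\ell(u,u')$ is the $dI$-measure of the set of $I\in\cI$ with $|I|\leq\ell$ which contain $u$ and $u'$. Likewise $\varsigma_\ell(u)\leq\log(C/\ell)$ is the measure of the set of $I\in\cI$ with $|I|>\ell$ which contain $u$. Formula (\ref{U}) is entire in $g$.

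\st{Lemma 2}{Let $g$ range over a compact subset of $\{0\leq{\rm Re}\,g<1\}$, and write $h=1-{\rm Re}\,g$. Fix an integer $n_0$ with $n_0h\geq2$ on this set. There is a constant $B$, depending only on the set, $n_0$ and $K$, such that
\begin{align}
\frac1{n!}\int|U_n^\ell(X)|\,|\rho_X(I)|\,dX&\leq(B\ell^h)^n&&(n\geq1,\ I\in\cI,\ |I|\leq\ell),\label{b1}\\
\frac1{n!}\int|U_n^\ell(X)|\,dX&\leq(B\ell^h)^n/\ell&&(n\geq n_0).\label{b2}
\end{align}}

Let $\partial_I$ denote the derivative in the direction $1_I$. Suppose that $\ell\geq2\eps$ and $B|x|\ell^h\leq\frac12$. Then the Mayer series converges. An arc of length at least $\ell$, or the whole circle, can be cut into arcs with lengths in $[\ell/2,\ell]$. So (\ref{b1}) gives $|\partial_IV_\ell|\leq C|I|/\ell$ for such $I$. Regard $\theta$ as a Lipschitz function of one more standard Gaussian variable. Then $V_\ell(\varphi)$ is a Lipschitz function of the underlying noise:
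\begin{equation}\label{lip}
|\nabla V_\ell|^2\leq C\int_{|I|>\ell}|\partial_IV_\ell|^2\,dI+C|\partial_\T V_\ell|^2\leq C\ell^{-2}.
\end{equation}

\subsection{Removing the cutoff}
{}From now on $g\in(0,1)$ is real unless stated otherwise. The next two results identify the limit and bound the rate of convergence. They are proved in Appendix B.

\st{Proposition 3}{For $x\geq0$ we have $\lim_{\eps\downarrow0}v_\eps(x)=v(g,\mu)$, where $\mu=(2^{1+g}\pi x/\Gamma(g))^2$.}

\st{Proposition 4}{There is $c>0$ such that, for small $\eps$, any two regularisations of accuracy $\eps$ satisfy
$$|v_{\cI,\nu}(x)-v_{\cI',\nu'}(x)|\leq C\eps^c,\qquad 0\leq x\leq\eps^{-c}.$$}

In Proposition 4, take the second regularisation to be uniform and let its cutoff tend to zero. Proposition 3 and (\ref{screen}) then give the following.

\st{Theorem 1}{Let $0<g<1$. There is $c>0$ such that, for small $\eps$, every regularisation of accuracy $\eps$ satisfies $v_{\cI,\nu}(\eps^{-c})\leq C\eps^{c/2}$.}

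\subsection*{Appendix B. Proofs}

{\bf B.1 Proof of Lemma 2:}
Adding arcs in order of length gives the Polchinski equation
$$
dV=g\,\big(\partial_I^2V+(\partial_IV)^2\big)\,dI .
$$
In integral form it says that, for $n\geq2$,
\begin{equation}\label{duh}
U^\ell(X)=-g\int_{I'\in\cI,\ \tau\leq\ell}dI'\;e^{-gW}\sum_{X=Y\sqcup Y'}\rho_Y(I')\,\rho_{Y'}(I')\,U^\tau(Y)\,U^\tau(Y').
\end{equation}
Here $\tau=|I'|$, the sum is over ordered decompositions into non-empty parts, and $W\geq0$ is the integral of $\rho_X(I'')^2$ over the $I''\in\cI$ with $\tau<|I''|\leq\ell$. Note that $dI'\leq C\tau^{-2}du'\,d\tau$, where $u'$ is the left endpoint of $I'$. By (\ref{U}), a non-zero term has $X$ inside the interval $J$ of length $2n\tau$ concentric with $I'$.

We prove (\ref{b1}) by induction, with a constant $B_n$ in place of $B^n$. For $n=1$ it follows from (R2) and $|U_1^\ell|\leq(C/\ell)^{1-h}$.

Let $2\leq n<n_0$. For fixed $I'$, the sum in (\ref{duh}) has $L^1(dX)$ norm at most $C\tau^{nh}$, by induction. If $\rho_X(I)\neq0$, one of two cases occurs.
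\begin{itemize}
\item $J$ contains an endpoint of $I$. This confines $u'$ to a set of measure $4n\tau$.
\item $J\subset I$, and $X$ has non-zero total charge. This confines $u'$ to a set of measure $\ell$. Every arc containing $J$ lies in $\cI$ by (R1) and has $\rho_X^2\geq1$. Therefore
$$
W\geq\int_{2n\tau}^\ell(l-2n\tau)\,l^{-2}\,dl\geq\log\frac{\ell}{2n\tau}-1,\qquad |e^{-gW}|\leq C(\tau/\ell)^{1-h}.
$$
\end{itemize}
Since $|\rho_X(I)|\leq n$, the left side of (\ref{b1}) is at most
$$
C\int_0^\ell(\ell/\tau)^h\,\tau^{nh}\,\frac{d\tau}\tau\leq C\ell^{nh}.
$$

For $n\geq n_0$ we prove a stronger bound. Let $N_X(I)$ be the number of points of $X$ in $I$. We claim that for every arc $I$, and every $L\geq\max(|I|,\ell)$,
\begin{equation}\label{b3}
\frac1{n!}\int|U_n^\ell(X)|\,N_X(I)\,dX\leq B_nL\,\ell^{nh-1}.
\end{equation}
In (\ref{duh}) use $|e^{-gW}|\leq1$ and $N_X=N_Y+N_{Y'}$. By symmetry it suffices to treat $N_Y$. Let $Y$ have $k$ points. Integration over $Y'$ gives $B_{n-k}\tau^{(n-k)h}$.

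If $k\geq n_0$, use $\int|\rho_Y(I')|\,du'\leq k\tau$ and then (\ref{b3}) for $Y$. If $k<n_0$, use $N_Y(I)\leq k$ and (\ref{b1}) for $Y$, and note that $u'$ is confined to a set of measure $(2k+1)L$. In both cases the integral over $Y$ and $u'$ is at most $CkB_kL\tau^{kh}$, with $C$ independent of $n$ and $k$. Finally
$$
k\int_0^\ell\tau^{nh-2}\,d\tau\leq\frac2h\,\ell^{nh-1}.
$$
So (\ref{b3}) holds with $B_n=C\sum_{k=1}^{n-1}B_kB_{n-k}$. This is the Catalan recursion, and its solution grows at most geometrically. Taking $L=\ell$ in (\ref{b3}) gives (\ref{b1}). Covering $\T$ by arcs of length $\ell$ gives (\ref{b2}), after enlarging $B$.\QED

\noindent{\bf B.2 Proof of Proposition 3:}
By (\ref{ibp}), $v_\eps=c_\eps(1)-c_\eps(1)^2\av{|\rho_1|^2}$.

We first show that the Taylor coefficients in $x$ converge. For a function $F$ on $\T$, put
$$
Z(F)=\int_0^{2\pi}e^{V_\pi(\theta+F)-V_\pi(0)}\,d\theta .
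$$
Then $\av{|\rho_1|^2}$ is the sum of $-\partial_t^2Z(tF)|_{t=0}/Z(0)$ over $F=\cos u$ and $F=\sin u$. The functions $1$, $\cos u$ and $\sin u$ are superpositions of indicators of half circles. Also $|\rho_X(F)|\leq n$. So (\ref{b1}) bounds each Taylor coefficient of $V_\pi(\theta)-V_\pi(0)$, $\partial_FV_\pi(\theta)$ and $\partial_F^2V_\pi(\theta)$. It follows that each Taylor coefficient of $v_\eps$ is holomorphic in $g$, and is locally bounded in the strip $0<{\rm Re}\,g<1$ uniformly in $\eps$.

Fix the order of the coefficient, and take $g>0$ small enough. Dominated convergence then applies to the Coulomb integrals. The Boltzmann weight of $n$ pairs tends to $4^{gn}$ times the one in Section 4.1, so we obtain the coefficients of (\ref{Z}) with $\mu\Gamma(g)^2=(2^{1+g}\pi x)^2$. By Propositions 1 and 2, the limit is the corresponding coefficient of $v(g,\mu)$. The latter is analytic along $(0,1)$. By Vitali's theorem the convergence, and the value of the limit, extend to all $g\in(0,1)$.

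Now fix a real $g$ and $x_0>0$. Choose $\ell\leq1$ with $B(x_0+1)\ell^h\leq\frac12$. Applying (\ref{ibp}) to $\varphi_1$, the first Fourier mode of $\varphi$, gives
$$
c_\ell(1)-c_\ell(1)^2\av{|\rho_1|^2}=\frac{E\,|\varphi_1|^2e^{V_\ell-EV_\ell}}{E\,e^{V_\ell-EV_\ell}} .
$$
By (\ref{lip}) and Gaussian concentration, the numerator and the denominator are holomorphic in the disc $|x|<x_0+1$ and bounded there uniformly in $\eps$. For real $x$ the denominator is at least $1$, by Jensen's inequality. Hence the $v_\eps$ are uniformly bounded on a fixed complex neighbourhood of $[0,x_0]$. Their Taylor coefficients at $0$ converge to those of $v$, so $v_\eps\to v$ on $[0,x_0]$.\QED

\noindent{\bf B.3 Proof of Proposition 4:}
Fix $g_1\in(g,1)$ and an integer $n_0\geq8/(1-g_1)$. Put $\ell=\eps^\delta$, where $\delta\in(0,\frac12)$ will be chosen small, and let $0\leq x\leq\ell^{-h/2}$. The free law of $\varphi$ is the same for both regularisations. By Lemma 1, $\av{|\phi_1-\varphi_1|^2}\leq C\ell$ and $\av{|\varphi_1|^2}\leq g$. It therefore suffices to compare the two values of $\av{|\varphi_1|^2}$.

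Write $V_\ell-V'_\ell=W_0+W_1$, where $W_0$ contains the terms of order $n<n_0$. By (\ref{b2}), $|W_1|\leq C\ell^3$. Let $\|\varphi\|$ be the H\"older seminorm of exponent $\frac14$. We claim that there is $c_1>0$, independent of $\delta$, such that
\begin{equation}\label{diff}
|\partial_I(V_{\ell,n}-V'_{\ell,n})(\varphi)|\leq C\eps^{c_1}\ell^{-1}(1+\|\varphi\|)
\end{equation}
for $n<n_0$, and for $I=\T$ or $I$ an arc of length at least $\ell$.

To prove this, keep the function $\varphi$ fixed and vary the parameter $g$ in (\ref{U}). By (\ref{b1}), the left side of (\ref{diff}) is at most $C/\ell$ on the rectangle $0<{\rm Re}\,g<g_1$, $|{\rm Im}\,g|<1$. By the two constants theorem it is enough to prove (\ref{diff}), with $c_1=\frac18$, on the segment $0<g\leq1/(4n_0^2)$.

On this segment the prefactor in (\ref{U}) is a constant, at most $C/\ell$. If $\gamma_\ell(u,u')>\log(C/y)$, then some arc of $\cI$ shorter than $y$ contains $u$ and $u'$. By (R1) and (R2), the set of such $u'$ has $\nu$-measure at most $2Ky$. Thus $\int e^{\gamma_\ell(u,u')/2}d\nu(u')\leq C$. H\"older's inequality now shows that the sum over graphs is bounded in $L^2(\nu^{\otimes n})$.

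Consider the configurations in which two points are within $\eps^{1/2}$ of each other, or one point is within $\eps^{1/2}$ of an endpoint of $I$. They have measure $O(\eps^{1/2})$, so they contribute $O(\eps^{1/4}/\ell)$. For the remaining configurations, $\gamma_\ell$ is the same for both regularisations and has Lipschitz constant $C\eps^{-1/2}$, and each term of the sum over graphs is at most $C\eps^{-1/8}$. By (R2), the monotone coupling of $\nu$ and $\nu'$ moves points by $O(\eps)$. This changes the integrand by at most
$$
C\ell^{-1}\eps^{-1/8}\big(\eps^{1/2}+\eps^{1/4}\|\varphi\|\big).
$$
This proves (\ref{diff}).

Let $\|\cdot\|_p$ denote $L^p$ norms under the free measure, with $p\geq2$. The increments of $\varphi$ have variance at most $C|u-u'|/\ell$, so $\|\varphi\|$ has $L^p$ norm at most $C\sqrt{p/\ell}$. We use the Gaussian inequality $\|F-EF\|_p\leq C\sqrt p\,\|\,|\nabla F|\,\|_p$ \cite{Pis}. With (\ref{diff}) it gives
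$$
\|W_0-EW_0\|_p\leq Cp\,\eps^{c_1}\ell^{-C_0},
$$
where $C_0$ depends only on $n_0$.

For $0\leq t\leq1$, let $M_t$ be the normalised density proportional to $\exp(V'_\ell+t(V_\ell-V'_\ell))$, and let $\av{\cdot}_t$ be the corresponding average. By (\ref{lip}), $\|M_t\|_2\leq e^{C/\ell^2}$, while $\|M_t\|_1=1$. Take $p=2\ell^{-2}$, with conjugate exponent $p'$. Interpolation gives $\|M_t\|_{p'}\leq\|M_t\|_2^{2/p}\leq C$. Hence $\av{F^2}_t^{1/2}\leq C\|F\|_{2p}$ for every real $F$.

The $t$-derivative of $\av{|\varphi_1|^2}_t$ is the covariance of $|\varphi_1|^2$ and $W_0+W_1$. Since $\|\,|\varphi_1|^2\|_{2p}\leq Cp$, it is at most
$$
C\ell^{-2}\big(\ell^3+\eps^{c_1}\ell^{-C_0-2}\big).
$$
This is $O(\ell)$ if $\delta$ is small enough. The proposition follows with $c=\delta h/2$.\QED

\section{The Schmid transition}

For both models, and for $\omega\in\frac{2\pi}N\Z$ with $0<|\omega|\leq\pi$, put
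$$
G(\omega)=\frac1N\Big\langle\Big|\sum_{t=0}^{N-1}\phi(t)e^{-i\omega t}\Big|^2\Big\rangle .
$$
Different modes are orthogonal, by translation invariance. Counting $\omega=\pm\pi$ once, we have
\begin{equation}\label{DG}
D_N(t)=\frac1N\sum_{\omega\neq0}|1-e^{i\omega t}|^2\,G(\omega).
\end{equation}

\subsection{Localisation}

\st{Theorem 2}{Let $0<g<1$. For the particle and for the chain there are $C,c>0$ such that
\begin{equation}\label{loc}
\frac1N\sum_{0<|\omega|\leq\omega_0}G(\omega)\leq C\omega_0^{\,c}
\end{equation}
for all $N$ and all $\omega_0\in(0,\pi]$. In particular $D_N(t)$ is bounded uniformly in $N$ and $t$.}

\pf By Lemma 1 we may assume that $\kappa<\infty$. Put $a=2\pi/N$, and identify the time $t$ with the angle $at$. Let $R_0$ be a large constant, and let $R_0\leq R\leq N/2$.

{\em Step 1: the covariance.} For a small constant $\eps_0\in(0,1)$, the free covariance is dominated by that of the uniform regularisation with cutoff $\eps_0a$. For the particle this is the inequality $1/A(ak)\leq Nc_{\eps_0a}(k)$, which follows from the second bound in (\ref{ck}). For the chain, restrict the regularised field to the lattice. By the first bound in (\ref{ck}), its spectral density at $\omega=ak$ is
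$$
N\sum_{j\in\Z}c_{\eps_0a}(k+jN)\geq\frac{2\pi g}{|\omega|}+c\log\frac1{\eps_0}-C .
$$
By (\ref{A}), this exceeds $1/A(\omega)$ when $\eps_0$ is small. By Lemma 1, passing to the regularised field can only increase variances.

{\em Step 2: a M\"obius map.} Let $b=1-R/N$ and $M(z)=(z-b)/(1-bz)$, regarded also as a map of $\T$. Then $|M'|\leq2N/R$, and $|M'|$ changes by a bounded factor over angular distances at most $a$. Transport the field by $M$. The measure $dI$ is invariant. Replacing an arc by its complement changes only the sign of its noise and the constant $\theta$. So the transported field is the one of Section 5.1, with
$$
\cI=\{I:|M^{-1}(I)|\geq\eps_0a\}.
$$
Here we used that the preimage of the complement of an arc has length at least $\pi R/2N>a$.

Let $T_j$ be the image of $[aj,a(j+1))$. For the particle take $\nu=du$. For the chain take $\nu=\sum_j|T_j|\,\delta_{M(aj)}$. If $I\in\cI$ meets $T_j$, then $|I|\geq c\,\eps_0|T_j|$. Moreover $|T_j|\leq4\pi/R$. So $(\cI,\nu)$ is a regularisation of accuracy $\eps=4\pi/R$, with $K$ independent of $N$ and $R$.

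{\em Step 3: the coupling.} On $T_j$ we have $e^{\varsigma}\leq C/|T_j|$. In the original time variable, the coupling of (\ref{wt}) per site, or per unit time, is therefore at most
$$
Cx\,|T_j|^{h}\leq CxR^{-h}.
$$
Take $x=\eps^{-c}$ as in Theorem 1. The exponent there satisfies $c<h$, by its choice in Appendix B.3. For large $R_0$ the coupling is then smaller than $\kappa$ everywhere. By Lemma 1, variances in the original model are bounded by those in the model (\ref{wt}).

{\em Step 4: the observable.} Put $z_j=e^{iaj}$ and
$$
\Lambda=\sum_{j=0}^{N-1}\phi(j)\,\big(M(z_{j+1})-M(z_j)\big).
$$
In the transported picture, $\Lambda/2\pi i$ is obtained from $\phi_1$ by replacing $\phi$ on each $T_j$ by its value at the left endpoint. The difference is the integral of $\phi$ against a measure of total mass zero, which gives each $I\in\cI$ a mass at most $C\min(|I|,\eps)$ in modulus. Its free variance is therefore $O(\eps)$. Lemma 1 and Theorem 1 give $\av{|\Lambda|^2}\leq CR^{-c}$ in the original model, for some $c>0$.

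On the other hand, $M(z)=-b+(1-b^2)\sum_{k\geq1}b^{k-1}z^k$. The coefficients with $k\geq1$ are positive, so orthogonality of the modes gives
$$
\av{|\Lambda|^2}\geq N\sum_{1\leq k\leq N/2}(1-b^2)^2\,b^{2k-2}\,|1-e^{iak}|^2\,G(ak)\geq\frac cN\sum_{N/2R\leq k\leq N/R}G(ak).
$$
Sum over dyadic values of $R$. The frequencies above $2\pi/R_0$ contribute a bounded amount, by Lemma 1. This proves (\ref{loc}), and (\ref{DG}) gives the last statement.\QED

\subsection{Duality}

\st{Theorem 3}{Let $g>1$. For the particle and for the chain,
$$D_N(t)=4g\log t+O(1)$$
uniformly in $N$ and $1\leq t\leq N/2$.}

\pf The upper bound follows from Lemma 1. We prove the lower bound.

{\em The chain.} By Lemma 1 we may take $\kappa=\infty$. Poisson summation gives
$$
G(\omega)=\frac1{A(\omega)}-\frac{\av{|\hat q(\omega)|^2}}{NA(\omega)^2},
$$
where $q\in\Z^N$ has sum zero and weight $\exp(-\frac1{2N}\sum_{\omega\ne0}|\hat q(\omega)|^2/A(\omega))$. Write $2\pi q(t)=\tilde\phi(t+1)-\tilde\phi(t)$. Then $\tilde\phi$ is the discrete Gaussian chain with
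$$
\tilde A(\omega)=\frac{|1-e^{i\omega}|^2}{4\pi^2A(\omega)}=\frac{g|\omega|}{2\pi}+O(\omega^2).
$$
Its parameter is $1/g<1$. In terms of its two-point function $\tilde G$, we have
$$
0\leq\frac1A-G=\frac{\tilde A}A\,\tilde G\leq C\tilde G .
$$
By Theorem 2, $N^{-1}\sum_{\omega\ne0}\tilde G(\omega)$ is bounded. So (\ref{DG}) differs from its free value by $O(1)$.

{\em The particle.} We bound $D_N$ below by that of a chain with the same $g$. Write $\phi=\bar\phi+\zeta$, where $\bar\phi$ interpolates the values at integer times linearly. Let $Q_0$ be the quadratic form with symbol $|\omega|$. In $L^2$ norms,
$$
\|\phi'\|^2=\|\bar\phi'\|^2+\|\zeta'\|^2,\qquad \|\zeta\|\leq\|\zeta'\| .
$$
By the Cauchy-Schwarz inequality,
$$
Q_0(\phi)\leq Q_0(\bar\phi)+\|\bar\phi'\|^2+2\|\zeta'\|^2 .
$$
Replace the free action by the resulting upper bound. This decreases the covariance, and it makes $\zeta$ a family of independent Brownian bridges. Next add the potential $\kappa'\sum_{t\in\Z/N\Z}\cos\phi(t)$ and let $\kappa'\to\infty$. By Lemma 1, both operations decrease $D_N$.

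Now $\phi(t)=2\pi n_t$ with integers $n_t$. Averaging over the bridges leaves the weight
$$
e^{-Q(n)}\prod_t u(n_{t+1}-n_t),\qquad e^{-\kappa}\leq u\leq e^\kappa .
$$
The form $Q$ belongs to a chain satisfying (\ref{A}), because $Q_0(\bar\phi)$ has the lattice symbol
$$
\sum_{j\in\Z}|\omega+2\pi j|\,\Big(\frac{2\sin(\omega/2)}{\omega+2\pi j}\Big)^4=|\omega|+O(|\omega|^3).
$$

It remains to remove $u$. We use a comparison in the style of Wells \cite{We}. Let $n$ have the weight above, and let $n'$ be independent with weight $\exp(-Q(n')-L\sum_t(n'_{t+1}-n'_t)^2)$. Let $\alpha$ and $\alpha'$ be the sequences of increments of $n+n'$ and $n-n'$. They are integer sequences with sum zero, and they agree modulo $2$. Regard $Q$ as a function of the increments. The joint weight is
$$
e^{-Q(\alpha)/2}\,e^{-Q(\alpha')/2}\prod_t\mathcal P(\alpha_t,\alpha'_t),\qquad
\mathcal P(i,j)=1_{\{i\equiv j\bmod 2\}}\;e^{-L(i-j)^2/4}\,u\Big(\frac{i+j}2\Big).
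$$
The symmetric kernel $\mathcal P$ has diagonal entries at least $e^{-\kappa}$. Its off-diagonal row sums are at most $e^\kappa\sum_{k\neq0}e^{-Lk^2}$. So it is positive definite when $L$ is large, depending only on $\kappa$.

For a real linear function $\Lambda$ of the increments, $\Lambda(n)^2-\Lambda(n')^2=\Lambda(\alpha)\Lambda(\alpha')$. This has non-negative expectation, by positive definiteness. Take $\Lambda(n)=2\pi(n_t-n_0)$. Then $D_N(t)$ is bounded below by the corresponding quantity for $n'$. Since $n'$ is a discrete Gaussian chain satisfying (\ref{A}) with the same $g$, the first part of the proof applies.\QED

Theorems 2 and 3 together give (\ref{main}).

\begin{thebibliography}{99}\small
\bibitem{BLZ1} V.~Bazhanov, S.~Lukyanov and A.~Zamolodchikov, Spectral determinants for Schr\"odinger equation and $Q$-operators of conformal field theory, hep-th/9812247.
\bibitem{BLZ2} V.~Bazhanov, S.~Lukyanov and A.~Zamolodchikov, Higher-level eigenvalues of $Q$-operators and Schr\"odinger equation, Adv.\ Theor.\ Math.\ Phys.\ 7 (2003) 711.
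\bibitem{BK} D.~Brydges and T.~Kennedy, Mayer expansions and the Hamilton-Jacobi equation, J.\ Stat.\ Phys.\ 48 (1987) 19.
\bibitem{Bul} S.~A.~Bulgadaev, Phase diagram of a dissipative quantum system, JETP Lett.\ 39 (1984) 315.
\bibitem{CaLe} A.~O.~Caldeira and A.~J.~Leggett, Quantum tunnelling in a dissipative system, Ann.\ Phys.\ 149 (1983) 374.
\bibitem{CL} A.~L.~Carey and E.~Langmann, Loop groups, anyons and the Calogero-Sutherland model, Commun.\ Math.\ Phys.\ 201 (1999) 1.
\bibitem{DT} P.~Dorey and R.~Tateo, Anharmonic oscillators, the thermodynamic Bethe ansatz, and nonlinear integral equations, J.\ Phys.\ A 32 (1999) L419.
\bibitem{FLS} P.~Fendley, F.~Lesage and H.~Saleur, Solving 1d plasmas and 2d boundary problems using Jack polynomials and functional relations, hep-th/9409176.
\bibitem{FZw} M.~P.~A.~Fisher and W.~Zwerger, Quantum Brownian motion in a periodic potential, Phys.\ Rev.\ B 32 (1985) 6190.
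\bibitem{FP} J.~Fr\"ohlich and Y.~M.~Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, Commun.\ Math.\ Phys.\ 59 (1978) 235.
\bibitem{FZ} J.~Fr\"ohlich and B.~Zegarlinski, The phase transition in the discrete Gaussian chain with $1/r^2$ interaction energy, J.\ Stat.\ Phys.\ 63 (1991) 455.
\bibitem{Gar} C.~Garban, Invisibility of the integers for the discrete Gaussian chain via a Caffarelli-Silvestre extension of the discrete fractional Laplacian, preprint (2023).
\bibitem{Gin} J.~Ginibre, General formulation of Griffiths' inequalities, Commun.\ Math.\ Phys.\ 16 (1970) 310.
\bibitem{KF} C.~L.~Kane and M.~P.~A.~Fisher, Phys.\ Rev.\ B 46 (1992) 15233.
\bibitem{KH} K.~H.~Kjaer and H.~J.~Hilhorst, The discrete Gaussian chain with $1/r^n$ interactions: exact results, J.\ Stat.\ Phys.\ 28 (1982) 621.
\bibitem{LRV} H.~Lacoin, R.~Rhodes and V.~Vargas, A probabilistic approach of ultraviolet renormalization in the boundary sine-Gordon model, Probab.\ Theory Relat.\ Fields 185 (2023) 1.
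\bibitem{Mac} I.~G.~Macdonald, {\em Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford, 1995.
\bibitem{Mas} K.~Masuki, H.~Sudo, M.~Oshikawa and Y.~Ashida, Absence versus presence of dissipative quantum phase transition in Josephson junctions, Phys.\ Rev.\ Lett.\ 129 (2022) 087001.
\bibitem{Mur} A.~Murani et al., Absence of a dissipative quantum phase transition in Josephson junctions, Phys.\ Rev.\ X 10 (2020) 021003.
\bibitem{Olv} F.~W.~J.~Olver, {\em Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem{Pis} G.~Pisier, Probabilistic methods in the geometry of Banach spaces, Lecture Notes in Math.\ 1206 (1986) 167.
\bibitem{Sch} A.~Schmid, Diffusion and localization in a dissipative quantum system, Phys.\ Rev.\ Lett.\ 51 (1983) 1506.
\bibitem{We} D.~Wells, {\em Some moment inequalities and a result on multivariable unimodality}, Ph.D.\ thesis, Indiana University, 1977.
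\end{thebibliography}

\end{document}
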